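# The exact threshold for identifying latent factors in high-dimensional time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $p$-dimensional series is the sum of a regression term, finitely many serially dependent factors, and Gaussian white noise with an arbitrary unknown covariance. We determine which factors can be identified from $T\asymp p$ observations. A single factor is detectable when the autocorrelations of its oracle score satisfy $\sum_{k\ne0}R_k^2>p/(T-p)$, and undetectable under the reverse inequality. In general the factors split into irreducible blocks, and the criterion for a block is $\|\sum_{k\neq0}R_k\otimes R_k\|>p/(T-p)$. One polynomial-time estimator, using no knowledge of the model parameters, finds the number and the dynamics of all factors above this threshold. Below it no method can detect or estimate a factor. For one factor we also find the best possible accuracy of recovery.

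## 1. Introduction

Chang, Guo and Yao [1], following [2,3], study the model
$$y_t=Dz_t+Ax_t+\varepsilon_t,\qquad t=1,\dots,T.\tag{1}$$
Here $y_t\in\mathbb R^p$ and the regressors $z_t$ are observed, $x_t\in\mathbb R^r$ is latent, and $\varepsilon_t$ is white noise. The attraction of the model is that the noise covariance $\Sigma$ is unrestricted: factors are identified by serial dependence alone. The basic questions are which factors can be found in this way, and how to count them.

**Best previous results.** Take $p\asymp T$.

- For factors independent of the noise, the rates in [1] require the factor strength to grow faster than $\sqrt p$.
- Zhang, Pan, Yao and Zhou [4] and Qiao, Wang, Yao and Zhang [5] estimate $r$ consistently when the strengths grow like a positive power of $p$ and the noise covariance is bounded. Gao and Tsay [6] allow diverging noise eigenvalues.
- Li, Wang and Yao [7] reach factors of bounded strength. They find the phase transition of one statistic, the singular values of the lag-one autocovariance matrix. They assume $\Sigma=\sigma^2I$ and mutually independent factors.

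These results concern particular estimators. To my knowledge the limit for arbitrary estimators with unknown $\Sigma$ was not known, even for $r=1$.

**What is new.** Theorems 1 and 2 give that limit, with its exact constant, for every $r$ and arbitrary dependence between the factors. Theorem 1 also covers mixed strengths, nonstationary factors and endogenous regressors. Theorem 3 shows that the same threshold governs recovery of the factors, and gives the optimal accuracy when $r=1$.

**Sources of the methods.** The transformation $E\mapsto E(I-E)^{-1}$ used below is the optimal spectral preprocessing from phase retrieval [8,9]. Its matrix version, and thresholds given by completely positive maps, appear for multi-index models in [10–12]. There the design is isotropic, the optimal preprocessing uses the true model, and optimality holds among spectral or message-passing methods. Matching information-theoretic bounds for some multi-view spiked models are in [13,14]. Our lower bound uses a conditioned second moment, as in [15]. The flow in Section 4 is in the spirit of the moving barrier of [16].

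## 2. Setting and results

The number $r$ and the dimension of $z_t$ are fixed. The $\varepsilon_t$ are i.i.d. $N(0,\Sigma)$ and independent of $(x,z)$. We assume $\Sigma\succ0$ and $\operatorname{rank}A=r$. All parameters may vary with $T$. Let
$$p/T\to c\in(0,\infty),\qquad \tau=\frac c{1-c}\ \text{ if }c<1,\qquad \tau=\infty\ \text{ if }c\ge1 .$$
The symbol $\int$ denotes the average over $\omega\in[-\pi,\pi]$. The norms $\|\cdot\|,\|\cdot\|_F,\|\cdot\|_1$ are the operator, Frobenius and nuclear norms. Throughout, $L=\lceil\log\log T\rceil$.

### Canonical form

Put
$$J=A^\top\Sigma^{-1}A,\qquad u_t=x_t+J^{-1}A^\top\Sigma^{-1}\varepsilon_t .$$
Thus $u_t$ is the generalized least squares factor score of an oracle who knows $D,A,\Sigma$.

Choose a $(p-r)\times p$ matrix $A_\perp$ with $A_\perp A=0$ and $A_\perp\Sigma A_\perp^\top=I$. The vectors $A_\perp\varepsilon_t$ are standard Gaussian and independent of $(u,z)$. With time indexing the columns, (1) becomes
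$$Y=DZ+B\begin{pmatrix}U\\ \Xi\end{pmatrix}.\tag{2}$$
Here $B$ is invertible, and $\Xi$ is a $(p-r)\times T$ standard Gaussian matrix independent of $(U,Z)$. Any invertible linear transformation of $u_t$ can be absorbed into $B$.

In the **stationary Gaussian case**, $J$ is fixed and $x$ is a fixed centered stationary Gaussian process, independent of $z$, with continuous spectral density. We then standardize $u_t$ and write
$$R_k=\mathbb E\,u_{t+k}u_t^\top=\int F(\omega)e^{ik\omega},\qquad R_0=I.$$
The density $F$ is continuous and positive definite. Every invertible $B$ arises from some $(A,\Sigma)$ with the given $J$.

### Blocks

An *autocorrelation sequence* is a sequence of real square matrices $R=(R_k)_{k\in\mathbb Z}$ with $R_0=I$, $R_{-k}=R_k^\top$, and all block Toeplitz matrices $[R_{i-j}]$ positive semidefinite. Write $R\cong R'$ if one orthogonal matrix conjugates every $R_k$ to $R'_k$. Define
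$$\lambda(R)=\sup_b\Big\|\sum_{0<|k|\le b}R_k\otimes R_k\Big\|\in[0,\infty].$$

Call $R$ *irreducible* if the $R_k$ have no common invariant subspace other than zero and the whole space. The family $(R_k)$ is closed under transposition, so $R$ is an orthogonal direct sum of irreducible *blocks*. They are unique up to order and equivalence. In the stationary Gaussian case they are the minimal mutually independent groups of scores.

A block $S$ is *supercritical*, *critical* or *subcritical* according as $\lambda(S)>\tau$, $=\tau$ or $<\tau$. Let $R^+$ be the sum of the supercritical blocks, and let $r_+$ be its dimension.

### Main theorems

Let $P$ be the projection of $\mathbb R^T$ onto the orthogonal complement of the rows of $Z$. Let $(\Lambda_k)_{st}=1\{s-t=k\}$. In Theorem 1 we assume that $UP$ has rank $r$, normalize $U$ so that $UPU^\top=TI$, and set
$$\tilde R_k=T^{-1}UP\Lambda_kPU^\top .$$
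These are the unobserved sample autocorrelations of the scores after regression on $z$.

**Theorem 1 (counting the factors).** Let $c<1$. The estimator $(\hat r,\hat R)$ of Section 5 is computable from $(Y,Z)$ in polynomial time, and its value does not depend on $D$ or $B$. Suppose $\tilde R_k\to R_k$ in probability for each $k$, with $R$ deterministic.

(a) $\mathbb P(r_+\le\hat r\le r)\to1$. In particular, $\hat r$ is consistent for $r$ if every block is supercritical.

(b) Suppose also that no block is critical and that $\max_{|k|\le L}\|\tilde R_k-R_k\|=o_p(L^{-2})$. Then $\mathbb P(\hat r=r_+)\to1$, and
$$\min_{O\text{ orthogonal}}\ \sum_{k\ge1}2^{-k}\|O\hat R_kO^\top-R_k^+\|\to0\quad\text{in probability.}$$

No stationarity, mixing or moment condition is placed on $(x,z)$. Trends and unit roots, for which $\lambda=\infty$, are allowed. In the stationary Gaussian case the convergence hypotheses hold by Chebyshev's inequality, with error $O_p(\sqrt{L/T})$.

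**Theorem 2 (impossibility).** In the stationary Gaussian case, suppose $\lambda=\lambda(R)<\tau$, and put $\sigma=1/(1+\lambda)$. Let $W$ be a uniformly distributed $p\times r$ matrix with orthonormal columns. Let $Y_0$ be a $p\times T$ standard Gaussian matrix, with $U,W,Y_0$ independent. Set
$$Y=\sqrt\sigma\,WU+(I-WW^\top)Y_0 .\tag{3}$$

(a) The law of $Y$ is contiguous to that of $Y_0$. That is, $\mathbb P(Y_0\in\mathcal B_T)\to0$ implies $\mathbb P(Y\in\mathcal B_T)\to0$.

(b) For any unit vectors $a(Y)\in\mathbb R^p$ and $v(Y)\in\mathbb R^T$, both $W^\top a$ and $Uv/\sqrt T$ tend to zero in probability.

For each $W$, (3) is an instance of (1) with the given $x$ and $J$, and its loading space is the range of $W$. Its noise covariance differs from $I$ by rank at most $r$, and has a condition number independent of $T$.

For general $R$ with no critical block, place the supercritical scores in $r_+$ separate coordinates. Apply Theorem 2 to the remaining blocks and coordinates, which are independent of these. Any estimator that is consistent for the model containing only $R^+$ then also returns $r_+$ under this mixture of full models. This proves the following.

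**Corollary.** In the stationary Gaussian case with no critical block, consider the given model together with the models obtained by deleting blocks. The number of factors can be estimated consistently in these models, uniformly over $D$ and $B$, if and only if every block is supercritical.

For example, take one AR(1) factor with unit variance and coefficient $\phi$. Then
$$\lambda=\Big(\frac J{1+J}\Big)^2\frac{2\phi^2}{1-\phi^2}.$$
With $\phi=0.8$ and $J=1$, the factor is detectable for $c<8/17$ and undetectable for $c>8/17$. Note also that the criterion applies to whole blocks. An arbitrarily weak fixed factor can be counted if it belongs to a supercritical block.

**Theorem 3 (recovery).** Consider the stationary Gaussian case without regressors, with $c<1$. Let $V$ be the row space of $Y$.

(a) For each supercritical block, one can compute from $V$, $R$ and $c$ a subspace of $\mathbb R^T$ of bounded dimension with the following property. With probability tending to one, its largest canonical correlation with the scores of that block is bounded away from zero.

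(b) Let $r=1$, $f=F$ and $\lambda(R)>\tau$. There is a unique $q\in(0,1)$ with
$$\int\frac{f}{1-q+(1-c)qf}=1 .\tag{4}$$
Let $K=[R_{s-t}]_{s,t\le T}$ and $\bar u=U^\top/\|U\|$. Let $\hat u$ minimize $v^\top K^{-1}v$ over unit vectors $v\in V$. Then $(\hat u^\top\bar u)^2\to q$ in probability, whatever $B$ is. This is optimal: under (3) with $\sigma=1-c$, every unit vector $v(Y)$ satisfies $(v^\top\bar u)^2\le q+o_p(1)$.

## 3. Three lemmas on autocorrelation sequences

For finitely supported $G$, define the symmetric matrix
$$\Psi(G,R)=\sum_{k\ne0}G_k\otimes R_k .$$
It acts on matrices by $M\mapsto\sum_{k\neq0} G_kMR_k^\top$. Let $N(G,R;x)$ be the number of its eigenvalues greater than $x$.

**Lemma 1.** Let $G,S$ be finitely supported, equal to $I$ at lag zero, with $G_{-k}=G_k^\top$ and $S_{-k}=S_k^\top$.

(i) $\|\Psi(G,S)\|\le\sqrt{\lambda(G)\lambda(S)}$.

(ii) $\lambda(G)$ is the largest eigenvalue of $\Psi(G,G)$. It does not increase when the pairs $G_{\pm k}$ are multiplied by weights in $[0,1]$.

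(iii) Suppose $G,S$ are irreducible, $\lambda(S)\le\lambda(G)$, and $\lambda(G)>0$ is an eigenvalue of $\Psi(G,S)$. Then $G\cong S$.

Part (i) is Haagerup's Cauchy–Schwarz inequality.

*Proof.* Let $M=O_1\Delta O_2^\top$ be a reduced singular value decomposition with $\|M\|_F=1$, and put $M_i=O_i\Delta O_i^\top$. Then
$$\langle M,\Psi(G,S)M\rangle=\sum_{k\ne0}\big\langle\Delta^{1/2}O_1^\top G_kO_1\Delta^{1/2},\ \Delta^{1/2}O_2^\top S_kO_2\Delta^{1/2}\big\rangle .$$
By Cauchy–Schwarz, its square is at most $\langle M_1,\Psi(G,G)M_1\rangle\langle M_2,\Psi(S,S)M_2\rangle$.

Taking $S=G$ shows that $\|\Psi(G,G)\|$ is the maximum of $\sum_{k\ne0}\operatorname{tr}(MG_kMG_k^\top)$ over unit $M\succeq0$. Each term of this sum is nonnegative. This gives (ii) and (i).

In (iii), take $M$ to be the eigenvector. Equality then holds throughout, so $\sum_{k\ne0} G_kM_1G_k^\top=\lambda(G)M_1$. The range of $M_1$ is therefore invariant under every $G_k$, and so $O_1$ is square. The same holds for $O_2$. Equality in Cauchy–Schwarz gives $O_1^\top G_kO_1=O_2^\top S_kO_2$ for all $k$. ∎

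A *probe* is a finitely supported autocorrelation sequence $G$ with $\sum_kG_ke^{-ik\omega}\succ0$ for all $\omega$ and $\lambda(G)<\tau$. Probes lie below the threshold, but they determine everything above it.

**Lemma 2.** Let $\tau<\infty$, and let $R,R'$ be autocorrelation sequences. Suppose that for every probe $G$, the matrices $\Psi(G,R)$ and $\Psi(G,R')$ have the same eigenvalues in $(\tau,\infty)$, with multiplicity. Then $R^+\cong R'^+$.

*Proof.* The spectrum of $\Psi(G,R)$ is the union of the spectra over the blocks of $R$. By Lemma 1(i), only supercritical blocks contribute above $\tau$. Discard the other blocks, and cancel equivalent blocks from the two sides. Suppose some block remains.

Put $w_k=(1-|k|/b)_+$ and $S^w=(\sqrt{w_k}S_k)$. For large $b$, every remaining $S^w$ is irreducible with $\lambda(S^w)>\tau$, and inequivalent blocks stay inequivalent. Indeed, $\lambda(S^w)\uparrow\lambda(S)$, and finitely many lags suffice to span $\{S_k\}$ and $\{S_k\oplus S'_k\}$.

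Choose the remaining block $S$, on either side, that maximizes $\mu=\lambda(S^w)$. Set
$$G_k=t\,w_kS_k\quad(k\ne0),\qquad \tau/\mu<t<\sqrt{\tau/\mu}.\tag{5}$$
By positivity of the Fejér kernel, $\sum_kG_ke^{-ik\omega}\succeq(1-t)I$. Also $\lambda(G)\le t^2\mu<\tau$. So $G$ is a probe.

For each block $S'$ we have $\Psi(G,S')=t\Psi(S^w,S'^w)$. Thus $t\mu>\tau$ is an eigenvalue on the side of $S$. It must also be an eigenvalue for a remaining block $S'$ on the other side. Lemma 1(iii) gives $S'\cong S$, a contradiction. ∎

The next inequality makes the lower bound sharp for every $r$.

**Lemma 3.** Let $F$ be the spectral density of $R$ in the stationary Gaussian case. Let $\kappa(\omega)$ be complex matrices with $\sup_\omega\|\kappa\|<1$, and put $Q=\int F^{1/2}\kappa F^{1/2}$. Then
$$\int\log\det(I-\kappa\kappa^*)\le\frac{\log\det(I-QQ^*)}{1+\lambda(R)} .$$

*Proof.* Let $\mathcal T$ be the linear map $\kappa\mapsto Q$. Since $\int F=I$, Cauchy–Schwarz gives $\|Q\|\le\sup\|\kappa\|$. By Parseval's identity,
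$$\mathcal T\mathcal T^*X=\int FXF=X+\sum_{k\ne0}R_kXR_k^\top .$$
So $\mathcal T$ has squared norm $1+\lambda(R)$ between the Frobenius $L^2$ spaces.

The Riesz–Thorin theorem holds for Schatten classes and for the $L^p$ spaces built on them [17]. Interpolating between the exponents $2$ and $\infty$ gives
$$\operatorname{tr}(QQ^*)^j\le(1+\lambda(R))\int\operatorname{tr}(\kappa\kappa^*)^j,\qquad j\ge1 .$$
Divide by $j$ and sum over $j$. ∎

## 4. Eliminating the noise rows

We work on $\mathbb R^d\otimes\mathbb R^T$ and identify a $d\times d$ matrix $X$ with $X\otimes I$. Let $\operatorname{Tr}$ be the partial trace over $\mathbb R^T$, so its values are $d\times d$ matrices.

If a symmetric $H$ is positive definite on $\mathbb R^d\otimes V$, its Schur complement $H/V$ is the matrix of the quadratic form
$$v\mapsto\min_{\eta\in\mathbb R^d\otimes V}(v+\eta)^\top H(v+\eta).$$
Let $g_1,\dots,g_n$ be independent $N(0,I_T)$ vectors, with $n\le T$. Let $V_k$ be the span of the first $k$. Define the operator $\mathcal S_E(X)=n^{-1}\operatorname{Tr}(EXE)$ on $d\times d$ matrices with the Frobenius norm.

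**Proposition 4.** Fix $a\ge1$. Let $E\prec I$ be deterministic and symmetric, and put $H=E(I-E)^{-1}$. Suppose
$$d,\ \|E\|,\ T/n\le L^a,\qquad\|n^{-1}\operatorname{Tr}E-I\|\le T^{-1/2},\qquad\|\mathcal S_E\|\le1-L^{-a}.$$
Let $v,v'$ be deterministic unit vectors and $T\ge T_0(a)$. With probability at least $1-T^{-1/10}$, the matrix $H$ is positive definite on $\mathbb R^d\otimes V_n$ and
$$|v^\top(H/V_n-E)v'|\le T^{-1/5}.$$

*Proof.* Write $\lesssim$ for inequality up to a factor $L^{O(1)}$, and note that $\exp(L^{O(1)})=T^{o(1)}$. Put $\epsilon=1/100$.

**Step 1: the flow.** Let $H(s)=E(I-sE)^{-1}$ for $0\le s\le1$. Then $H'=H^2\succeq0$, so positive definiteness on a subspace persists as $s$ increases.

For such a subspace $\mathbb R^d\otimes V$, let $\Pi v=v+\eta$ be the minimizer defining $C(s)=H(s)/V$. Then $C=\Pi^\top H\Pi=H\Pi$. The range of $\Pi'$ lies in $\mathbb R^d\otimes V$, which is orthogonal to the range of $H\Pi$. Hence
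$$C'=\Pi^\top H^2\Pi=C^2 .$$

We construct $C_k=H(k/n)/V_k$ inductively from $C_0=E$. Given $C=C_k$, set
$$\tilde C=C(I-C/n)^{-1},\qquad\zeta=I_d\otimes g_{k+1},\qquad\Theta=\zeta^\top\tilde C\zeta/n .$$
If $\|C\|<n$, the differential equation gives $\tilde C=H((k+1)/n)/V_k$. If also $\Theta\succ0$, positive definiteness extends to $V_{k+1}$. With $\Gamma=\Theta^{-1}$ we then have $C_{k+1}=\tilde C-n^{-1}\tilde C\zeta\Gamma\zeta^\top\tilde C$. Equivalently,
$$\Delta:=C_{k+1}-C_k=\tilde CM\tilde C,\qquad M=n^{-1}(I-C/n-\zeta\Gamma\zeta^\top).\tag{6}$$
Since $\mathbb E\zeta\zeta^\top=I$, this is nearly a martingale increment when $\Gamma$ is near $I$.

**Step 2: stopping and increment bounds.** Put $m_k=n^{-1}\operatorname{Tr}C_k-I$ and $\mathcal S_k=\mathcal S_{C_k}$. Stop at the first $k$ at which one of
$$\|m_k\|\le T^{-1/4},\qquad\|\mathcal S_k\|\le2L^a,\qquad\|C_k\|\le T^\epsilon\tag{7}$$
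fails. Before stopping, $\operatorname{tr}C^2/n=\operatorname{tr}\mathcal S_k(I)\lesssim1$ and $\tilde C^2\preceq2C^2$.

By the Hanson–Wright inequality, $\|\Theta-I-m_k\|\le T^{-2/5}$ except with conditional probability at most $T^{-3}$. On the exceptional event, use $\Gamma=I$ in (6). This modifies the process with total probability at most $T^{-2}$. We now always have
$$\|\Gamma-I\|\le\theta_k:=2\|m_k\|+2T^{-2/5}\le3T^{-1/4}.$$

Let $\mathbb E_k$ denote expectation given $g_1,\dots,g_k$. From (6),
$$\|\mathbb E_kM\|\le2\theta_k/n,\qquad\pm M\preceq\bar M:=\tfrac2n(I+\zeta\zeta^\top).$$
In particular $M=\bar M^{1/2}O\bar M^{1/2}$ with $\|O\|\le1$. For $X\succeq0$ determined by the past, diagonalization and Minkowski's inequality give
$$\big(\mathbb E_k[\operatorname{tr}(\bar MX)]^j\big)^{1/j}\le c_j\operatorname{tr}X/n .\tag{8}$$
Consequently:

- $\|\Delta\|_1\le\operatorname{tr}(\bar M\tilde C^2)$ has conditional moments $\lesssim1$ of each fixed order, and $\|\mathbb E_k\Delta\|_1\lesssim\theta_k$.
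- $v^\top\Delta v'$ has conditional $L^2$ norm $\lesssim T^{2\epsilon-1}$ and conditional mean $\lesssim\theta_kT^{2\epsilon-1}$.

The increments of $m_k$, $\mathcal S_k$ and $v^\top C_kv'$ thus have conditional $L^2$ norm $\lesssim T^{2\epsilon-1}$. By Doob's inequality, their stopped martingale parts stay below $T^{-2/5}$, except with probability $\lesssim T^{4\epsilon-1/5}$. The estimates below hold up to and including the stopping index.

**Step 3: the partial trace.** The drift of $m_k$ is $\lesssim\theta_k/n$. Gronwall's inequality gives $\|m_k\|\le T^{-2/5+o(1)}$.

**Step 4: the operator $\mathcal S_k$.** For $\|X\|_F=1$,
$$n(\mathcal S_{k+1}-\mathcal S_k)(X)=\operatorname{Tr}(\Delta XC+CX\Delta+\Delta X\Delta).$$
The first two terms have conditional mean $\lesssim T^{\epsilon-1/4}$.

For the third, write $\Delta=n^{-1}C\tilde C-n^{-1}w\Gamma w^\top$ with $w=\tilde C\zeta$. The first summand has norm $\lesssim T^{2\epsilon-1}$. Up to an error of that order in expected nuclear norm,
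$$\Delta X\Delta=n^{-1}w\Gamma\,(w^\top Xw/n)\,\Gamma w^\top .$$
The middle factor has conditional mean $\mathcal S_{\tilde C}(X)$ and standard deviation $\lesssim\|\tilde C\|\|\tilde C\|_F/n\lesssim T^{\epsilon-1/2}$. For any fixed $X'$ we have $\mathbb E_k\operatorname{Tr}(wX'w^\top)/n=\mathcal S_{\tilde C}(X')$. Also $\|\mathcal S_{\tilde C}-\mathcal S_k\|\lesssim T^{\epsilon-1}$. Therefore
$$\mathbb E_k(\mathcal S_{k+1}-\mathcal S_k)=n^{-1}\big(\mathcal S_k^2+O(T^{-1/5})\big).$$
The solution of $\mathcal S'=\mathcal S^2$ is $\mathcal S_E(I-s\mathcal S_E)^{-1}$, whose norm is at most $L^a$ on $[0,1]$. Comparing with it by Gronwall's inequality gives $\|\mathcal S_k\|\le L^a+T^{-1/5+o(1)}$.

**Step 5: the norm.** Put $\mu_j=\operatorname{tr}|C|^j/n$ and $\ell=200$. Expand $\operatorname{tr}(C+\Delta)^\ell$. The terms linear in $\Delta$ have conditional mean $\lesssim\theta_k\mu_{\ell+1}\le\mu_\ell$.

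A term with $j\ge2$ factors $\Delta$ has the form $\operatorname{tr}\prod_{i=1}^j(\Delta C^{a_i})$, with $\sum a_i\le\ell-2$. By the factorization of $M$, its absolute value is at most $\prod_i2\operatorname{tr}(\bar M|C|^{a_i+2})$. By Hölder's inequality and (8), its conditional mean is $\lesssim\prod_i\mu_{a_i+2}$.

Log-convexity of moments gives
$$\mu_{a_i+2}\le\mu_2^{1-a_i/(\ell-2)}\mu_\ell^{a_i/(\ell-2)}.$$
Since $\mu_2\lesssim1$, the product is $\lesssim1+\mu_\ell$. The drift of $\mu_\ell$ is therefore $\lesssim(1+\mu_\ell)/n$, and its stopped expectation is at most $T^{o(1)}$. By Markov's inequality, the norm bound in (7) fails with probability at most $T^{1-\ell\epsilon+o(1)}=T^{-1+o(1)}$.

**Conclusion.** With the stated probability, the process is neither stopped nor modified. All the matrices $\Theta$ are then positive definite, and $C_n=H/V_n$. The total drift of $v^\top C_kv'$ is $\lesssim T^{2\epsilon-1/4}=T^{-0.23}$, and its martingale part is at most $T^{-2/5}$. ∎

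**Inertia rule.** Condition on $(U,Z)$, with $\|U\|=O(\sqrt T)$. Take the $g_i$ to be the rows of $\Xi$, so $n=p-r$. The matrix $E$ may depend on $(U,Z)$. Inertia is additive under Schur complementation. Hence, except with probability $T^{-1/10+o(1)}$, the matrix
$$\Big(I\otimes\begin{pmatrix}U\\ \Xi\end{pmatrix}\Big)H\Big(I\otimes\begin{pmatrix}U\\ \Xi\end{pmatrix}\Big)^\top$$
has as many negative eigenvalues as a matrix of the form
$$T^{-1}(I\otimes U)E(I\otimes U)^\top+O(T^{-1/5+o(1)}).\tag{9}$$

## 5. The estimator and the proof of Theorem 1

Put $c_T=p/T$ and $\tau_T=p/(T-p)$. A *grid sequence* has dimension at most $L$, support in $|k|\le L$, and entries in $2^{-L}\mathbb Z$, with $G_0=I$ and $G_{-k}=G_k^\top$. Let $\mathcal G_T$ be the set of grid sequences with
$$\mathbf G:=\sum_kG_k\otimes\Lambda_k\succ0,\qquad\lambda(G)\le(1-1/L)\tau_T .$$
Whenever $\mathbf G\succ0$, define
$$E_G=(I\otimes P)\big(I-(1-c_T)\mathbf G\big)(I\otimes P),\qquad H_G=E_G(I-E_G)^{-1}.$$
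Let $\hat N(G)$ be the number of negative eigenvalues of $(I\otimes Y)H_G(I\otimes Y)^\top$. For scalar $G$ and no regressors, this counts the eigenvalues of $(YY^\top)^{-1}Y\mathbf G^{-1}Y^\top$ below $1-p/T$.

A grid sequence $R'$, possibly of dimension zero, *fits* if $[R'_{i-j}]_{i,j=0}^L\succeq0$ and
$$N(G,R';\tau_T+1/L)\le\hat N(G)\le N(G,R';\tau_T-1/L)\quad\text{for all }G\in\mathcal G_T .$$

**Definition.** $\hat R$ is a fitting sequence of smallest dimension, and $\hat r$ is its dimension. Ties are broken by a fixed rule. If nothing fits, put $\hat r=0$.

Positivity bounds all entries by one. So only $\exp(O(L^4))=T^{o(1)}$ sequences are involved, and the running time is polynomial. Since $H_G$ annihilates the regressors, $\hat N(G)$ does not depend on $D$. By Sylvester's law of inertia, it does not depend on $B$.

**Step 1: the counts.** We check the hypotheses of Proposition 4 for $E_G$. Clearly $E_G\prec I$ and $\|E_G\|=O(L)$.

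Inserting $P$ is a perturbation of rank $O(L)$ and norm $O(L)$. It changes $n^{-1}\operatorname{Tr}E$ and $\mathcal S_E$ by at most $L^{O(1)}/T$. Without $P$, we have $\operatorname{Tr}E=pI$ and
$$\mathcal S_E(X)=\frac Tn\Big(c_T^2X+(1-c_T)^2\sum_{k\ne0}(1-|k|/T)G_kXG_k^\top\Big).$$
By Lemma 1(ii), this operator has norm at most $(p/n)(1-(1-c_T)/L)$. So the hypotheses hold with $a=2$.

We may replace $U$ by $UP$ in the inertia rule. The main term of (9) is then exactly $(1-c_T)(\tau_TI-\Psi(G,\tilde R))$. A union bound shows that, with probability tending to one,
$$N\big(G,\tilde R;\tau_T+\tfrac1{2L}\big)\le\hat N(G)\le N\big(G,\tilde R;\tau_T-\tfrac1{2L}\big)\quad\text{for all }G\in\mathcal G_T .\tag{10}$$

**Step 2: no overestimation.** The sequence $\tilde R$ is an autocorrelation sequence. Multiply its nonzero lags by $1-2^{-L/2}$, truncate at lag $L$, and round to the grid. The block Toeplitz matrix of order $L+1$ remains positive semidefinite, and every $\Psi(G,\cdot)$ changes by $o(1/L)$. By (10) the rounded sequence fits. So $\hat r\le r$.

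Under the hypotheses of (b), $\Psi(G,\tilde R)=\Psi(G,R)+o_p(1/L)$ uniformly in $G$. By Lemma 1(i), a subcritical block $S$ contributes eigenvalues at most $\sqrt{\tau_T\lambda(S)}$. This is less than $\tau_T-1/L$ for large $T$. Hence the same rounding of $R^+$ fits, and $\hat r\le r_+$.

**Step 3: identification.** Choose events of probability tending to one on which (10) and Step 2 hold, and on which $\sum_{k\ge1}2^{-k}\|\tilde R_k-R_k\|\to0$ uniformly. Take any outcomes in these events, along any subsequence of $T$. Along a further subsequence, $\hat r$ is constant and $\hat R$ converges at every lag to an autocorrelation sequence $R'$.

Every probe with dyadic entries eventually lies in $\mathcal G_T$. For such a probe, the fitting inequalities and (10) give
$$N(G,R';\tau)=N(G,R;\tau),$$
provided $\tau$ is an eigenvalue of neither matrix. By approximation, this holds for all probes, with the same proviso.

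Multiplying the nonzero lags of a probe by $t\in(0,1]$ gives another probe. So $N(G,R';x)=N(G,R;x)$ for all but finitely many $x\ge\tau$. Lemma 2 yields $R'^+\cong R^+$.

Thus $\hat r\ge r_+$ on these events for all large $T$, which proves (a). In case (b) we also have $\hat r\le r_+$. Every limit $R'$ is then equivalent to $R^+$, which proves (b). ∎

## 6. Proof of Theorem 2

The condition $\lambda<\tau$ is equivalent to $1-\sigma<c$.

Let $K=\sum_kR_k\otimes\Lambda_k$ be the covariance of $U$. Its spectrum lies in a fixed compact subset of $(0,\infty)$. We use Szegő's theorem: $T^{-1}\operatorname{tr}\varphi(K)\to\int\operatorname{tr}\varphi(F)$ for continuous $\varphi$.

Let $\ell$ be the density of $N(0,\sigma K)$ with respect to $N(0,I)$. Let $\mathbb P_0$ be the standard Gaussian law of $Y$. The likelihood ratio of (3) with respect to $\mathbb P_0$ is $\mathcal L=\mathbb E_W\ell(W^\top Y)$.

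**Step 1: truncation.** For an $r\times T$ matrix $X$, put
$$\hat X_j=T^{-1/2}\sum_tX_te^{-it\omega_j},\qquad\hat F_X(\omega)=T^{-1}\sum_j\mathcal F_b(\omega-\omega_j)\hat X_j\hat X_j^* .$$
Here $\omega_j=2\pi j/T$, and $\mathcal F_b$ is the Fejér kernel of order $b$, with $\int\mathcal F_b=1$. Let
$$I_0=\tfrac12\Big(r\sigma-r-r\log\sigma-\int\log\det F\Big).$$
For $\epsilon\in(0,1)$, call $X$ *good* if
$$\log\ell(X)\le T(I_0+\epsilon),\qquad(1-\epsilon)\sigma F\preceq\hat F_X\preceq(1+\epsilon)\sigma F\ \text{ for all }\omega .$$
Fix $b=b(\epsilon)$ large. By Szegő's theorem, Fejér's theorem and the law of large numbers, $\sqrt\sigma U$ is good with probability tending to one.

Let $\tilde\ell=\ell1_{\rm good}$ and $\tilde{\mathcal L}=\mathbb E_W\tilde\ell(W^\top Y)$. By Cauchy–Schwarz, (a) follows once we show $\mathbb E_0\tilde{\mathcal L}^2=O(1)$.

Let $W'$ be an independent copy of $W$, and put $\rho=W^\top W'$. Given $(W,W')$, the pair $X=W^\top Y$, $X'=W'^\top Y$ has under $\mathbb P_0$ independent columns with covariance
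$$\Omega_\rho=\begin{pmatrix}I&\rho\\ \rho^*&I\end{pmatrix}.$$
So $\mathbb E_0\tilde{\mathcal L}^2=\mathbb E\,\Phi(\rho)$, where $\Phi(\rho)=\mathbb E_0\tilde\ell(X)\tilde\ell(X')$. The matrix $\rho$ is a corner of a Haar orthogonal matrix. Its density on $\|\rho\|<1$ is [18]
$$c_p\det(I-\rho\rho^\top)^{(p-2r-1)/2},\qquad c_p=O(p^{r^2/2}).\tag{11}$$

**Step 2: large overlaps.** Always $\Phi\le e^{2T(I_0+1)}$. By (11), the region $\|\rho\|>1-\eta$ contributes $o(1)$ for a small $\eta>0$ that does not depend on $\epsilon$.

**Step 3: small overlaps.** For $\|\rho\|\le\delta$ with $\delta$ small, drop the truncation. With $E=I-\sigma K$, Gaussian integration gives
$$\Phi(\rho)\le\det(I-E\rho E\rho^\top)^{-1/2}.$$
By Lemma 1(ii) and the choice of $\sigma$,
$$\operatorname{tr}(E\rho E\rho^\top)\le T\big((1-\sigma)^2+\sigma^2\lambda\big)\|\rho\|_F^2=T(1-\sigma)\|\rho\|_F^2 .$$
Hence $\log\Phi\le\frac T2(1-\sigma+O(\delta^2))\|\rho\|_F^2$. Since $1-\sigma<c$, (11) shows that this region contributes $O(1)$ for every sufficiently small $\delta$.

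**Step 4: intermediate overlaps.** Let $\delta<\|\rho\|\le1-\eta$. Let $\pi_\rho$ be the $\mathbb P_0$-probability that $X$ and $X'$ are both good. We may assume $\pi_\rho>0$.

Let $\mathbf M$ be the second moment matrix of $(X,X')$ conditioned on this event. The conditional law has relative entropy $-\log\pi_\rho$ with respect to the unconditioned law. Gaussian laws maximize entropy for given second moments, so
$$-2\log\pi_\rho\ge\operatorname{tr}\big((\Omega_\rho^{-1}\otimes I)\mathbf M\big)-\log\det\mathbf M+T\log\det\Omega_\rho-2rT .$$

Apply the discrete Fourier transform in time, and let $M_j$ be the $2r\times2r$ diagonal blocks of the transformed $\mathbf M$. Put $M(\omega)=T^{-1}\sum_j\mathcal F_b(\omega-\omega_j)M_j$. For $T\ge b$ this is a convex combination. Fischer's inequality and concavity give
$$\log\det\mathbf M\le\sum_j\log\det M_j\le T\int\log\det M.$$
The trace term is unchanged by the smoothing. Thus
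$$-\frac2T\log\pi_\rho\ge\int\big[\operatorname{tr}(\Omega_\rho^{-1}M)-\log\det M\big]+\log\det\Omega_\rho-2r .\tag{12}$$

The two diagonal blocks of $M(\omega)$ are the conditional means of $\hat F_X$ and $\hat F_{X'}$. Replace both by $(1+\epsilon)\sigma F$. The result $M'$ satisfies $M'\succeq M\succ0$ and $\|M'-M\|=O(\epsilon)$. Its off-diagonal block has the form $(1+\epsilon)\sigma F^{1/2}\kappa F^{1/2}$ with $\sup\|\kappa\|<1$.

Put $Q=\int F^{1/2}\kappa F^{1/2}$, so that $\int M'=(1+\epsilon)\sigma\Omega_Q$. Then
$$\int\operatorname{tr}(\Omega_\rho^{-1}M)\ge\sigma\operatorname{tr}(\Omega_\rho^{-1}\Omega_Q)-O(\epsilon/\eta).$$
Since $\sigma=1/(1+\lambda)$, Lemma 3 gives
$$\int\log\det M\le2r\log\sigma+2\int\log\det F+\sigma\log\det\Omega_Q+O(\epsilon).$$
Nonnegativity of Gaussian relative entropy gives
$$\operatorname{tr}(\Omega_\rho^{-1}\Omega_Q)-\log\det\Omega_Q\ge2r-\log\det\Omega_\rho .$$
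Substituting these three bounds in (12),
$$-\frac2T\log\pi_\rho\ge4I_0+(1-\sigma)\log\det\Omega_\rho-O(\epsilon/\eta).$$
Since $\Phi\le e^{2T(I_0+\epsilon)}\pi_\rho$, we obtain
$$\Phi(\rho)\le e^{O(T\epsilon/\eta)}\det(I-\rho\rho^\top)^{-(1-\sigma)T/2}.$$
By (11), this region contributes at most
$$O(p^{r^2/2})\,e^{O(T\epsilon/\eta)}(1-\delta^2)^{(c-1+\sigma-o(1))T/2}.$$
This tends to zero if $\epsilon$ is chosen small enough, after $\delta$ and $\eta$. Part (a) follows.

**Step 5: estimation.** Under (3), let $W,W'$ be conditionally independent draws from the posterior given $Y$. Both $W^\top Y$ and $W'^\top Y$ are good with probability tending to one. For $h>0$ we have $\mathbb P(\mathcal L<h)\le h$. Therefore
$$\mathbb P(\|W^\top W'\|>\delta)\le o(1)+h+h^{-1}\mathbb E\big[\Phi(\rho);\|\rho\|>\delta\big]=h+o(1).$$
Since $h$ and $\delta$ can be arbitrarily small, $\mathbb E\|W^\top W'\|_F^2\to0$. For any unit vector $a(Y)$,
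$$\mathbb E\|W^\top a\|^2\le\mathbb E\big\|\mathbb E[WW^\top\mid Y]\big\|_F\le\big(\mathbb E\|W^\top W'\|_F^2\big)^{1/2}\to0 .$$
Finally, $\sqrt\sigma\,Uv=W^\top Yv$ and $\|Y\|=O_p(\sqrt T)$. Taking $a$ proportional to $Yv$ completes (b). ∎

## 7. Proof of Theorem 3

### Part (a)

Let $S$ be the block and $U_S$ its rows. Take $G$ from (5), with $t$ chosen so that $\tau$ is not an eigenvalue of $\Psi(G,R)$. Then $N(G,S;\tau)\ge1$. Write $E=E_G$ and $H=H_G$, and let $d$ be the dimension of $G$.

Let $\mathcal N$ be the negative eigenspace of the compression of $H$ to $\mathbb R^d\otimes V$. All the following statements hold with probability tending to one. By (9), $\dim\mathcal N=N(G,R;\tau)$.

We first show that $H\preceq-sI$ on $\mathcal N$ for a fixed $s>0$. For a symmetric $d\times d$ matrix $\beta$, put
$$E_{\beta,s}=I-\big(I+\beta(H+sI)\beta\big)^{-1}.$$
At $(\beta,s)=(I,0)$, the derivative of $n^{-1}\operatorname{Tr}E_{\beta,s}$ in $\beta$ is $2(I-\mathcal S_E)+O(1/T)$. Its inverse is bounded uniformly in $T$, as are the second derivatives nearby. The implicit function theorem gives $\beta=I+O(s+1/T)$ with $\operatorname{Tr}E_{\beta,s}=nI$.

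Then $E_{\beta,s}=E+O(s+1/T)$, and $\beta$ preserves $\mathbb R^d\otimes V$. For small fixed $s$, (9) shows that $H+sI$ has the same number of negative eigenvalues on this space as $H$. This proves the claim.

Now let $\Pi$ be the projection onto $\mathbb R^d\otimes\operatorname{row}(U_S)$, and put $E'=I-(I+H+2\Pi)^{-1}$. This differs from $E$ by bounded rank and norm, so (9) applies to it. We have $\Pi E'\Pi\succeq\Pi/2$.

By the Woodbury formula, $E'-E=(I-E)\Pi X\Pi(I-E)$ with $X$ bounded. Sample cross-correlations between different blocks tend to zero. Hence only the $S$-block of (9) changes in the limit, and that block becomes positive definite.

So $H+2\Pi$ has fewer than $\dim\mathcal N$ negative eigenvalues on $\mathbb R^d\otimes V$. Some unit $v\in\mathcal N$ therefore satisfies $v^\top(H+2\Pi)v\ge0$, which gives $\|\Pi v\|^2\ge s/2$. The required subspace is the span of the $d$ components of the vectors in $\mathcal N$. ∎

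### Part (b)

**The root.** Let $\chi(q)$ be the left side of (4). It is strictly convex, with
$$\chi(0)=1,\qquad\chi(1)>1,\qquad\chi'(0)=1-(1-c)(1+\lambda)<0.$$
So (4) has a unique root in $(0,1)$, and $\chi'(q)>0$ there. Put
$$h=(1-q)\Big(\frac1{(1-c)f}-1\Big),\qquad\nu=\frac1{1+h},\qquad\alpha=\int\nu^2,\qquad\gamma=\int f\nu^2 .$$
Equation (4) says that $\int\nu=1-c$. Integrate the identity $(1-q)\nu+(1-c)qf\nu=(1-c)f$ against $1$ and against $\nu$. This gives
$$\int f\nu=1,\qquad(1-q)\alpha+(1-c)q\gamma=1-c .\tag{13}$$
Direct differentiation gives $(1-q)(1-c)\chi'(q)=1-c-\alpha$. Hence $\alpha<1-c$.

**The overlap.** Let $H=(1-q)(K^{-1}/(1-c)-I)$, so that $\hat u$ minimizes $v^\top Hv$ over unit $v\in V$. For small $s$, define $\beta(s)$ near $1$ and $\psi(s)$ by
$$\int\frac1{1+\beta(s)(h-s)}=1-c,\qquad\psi(s)=\int\frac f{1+\beta(s)(h-s)} .$$
Then $\beta(0)=\psi(0)=1$ and $\beta'(0)=\alpha/(1-c-\alpha)$. By (13),
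$$\psi'(0)=\gamma-(1-\gamma)\beta'(0)=1/q .$$

For small fixed $s,t$ of either sign, apply Proposition 4, conditionally on $U$, to
$$E=I-\big(I+\beta_T(H-sI+t\bar u\bar u^\top)\big)^{-1}.$$
Here $\beta_T\to\beta(s)$ is chosen so that $\operatorname{tr}E=n$ when $t=0$. Such a choice exists by Szegő's theorem and the intermediate value theorem. The rank-one term changes the trace by $O(1)$. At $s=0$ the scalar $\mathcal S_E$ tends to $(2c-1+\alpha)/c<1$, so the hypotheses hold for small $s,t$.

It follows that $H-sI+t\bar u\bar u^\top$ is positive definite on $V_n$. For continuous $\varphi$ we have $\bar u^\top\varphi(K)\bar u\to\int f\varphi(f)$ in probability. By the Sherman–Morrison formula, the Schur complement at $\bar u$ therefore has asymptotically the sign of
$$1-\big(\psi(s)^{-1}+\beta(s)t\big)^{-1}.$$
This changes sign at $t=(1-1/\psi(s))/\beta(s)=s/q+o(s)$.

Let $s_T(t)$ be the least eigenvalue of $H+t\bar u\bar u^\top$ on $V$. We have shown that it converges in probability to a function $qt+o(t)$ near $t=0$. For both signs of $t$,
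$$s_T(t)\le s_T(0)+t(\hat u^\top\bar u)^2 .$$
Letting $T\to\infty$ and then $t\to0$ from each side gives $(\hat u^\top\bar u)^2\to q$.

Taking $t=0$ and $s>0$ also gives a spectral gap. On $V$, the least eigenvalue of $H$ is $o_p(1)$. The second exceeds $s$, because $V_n$ has codimension one in $V$.

**Optimality.** Under (3) with $\sigma=1-c$, the posterior density of the unit vector $W$ is proportional to
$$\exp\Big(-\frac{W^\top YHY^\top W}{2(1-q)}\Big).$$
Let $\theta_1\le\theta_2\le\cdots$ and $e_i$ be the eigenvalues and eigenvectors of $YHY^\top$. Put $W_i=e_i^\top W$.

By rotational invariance, the singular values of $Y$ are distributed as those of a standard Gaussian matrix with one row multiplied by $\sqrt{1-c}+o_p(1)$. Since $c<1$, they are all of order $\sqrt T$. The spectral gap thus gives $\theta_1=o_p(T)$ and $1/(\theta_2-\theta_1)=O_p(1/T)$. It also gives
$$v_1:=Y^\top e_1/\|Y^\top e_1\|=\pm\hat u+o_p(1).$$

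Under the posterior, the signs of the $W_i$ are independent and symmetric. Moreover, $\mathbb E[W_i^2\mid Y]\le C/(\theta_i-\theta_1)$ for $i\ge2$. To see this, condition on all coordinates except $W_1$ and $W_i$. Their angle $\vartheta$ has density proportional to $e^{-b\sin^2\vartheta}$, with $b=(\theta_i-\theta_1)(W_1^2+W_i^2)/(2-2q)$. For such densities $b\,\mathbb E\sin^2\vartheta$ is bounded uniformly in $b\ge0$.

For any unit $v(Y)$, the sum $\sum_{i\ge2}W_ie_i^\top Yv$ therefore has conditional second moment $O_p(1)$. Hence
$$\sqrt{1-c}\;Uv=W^\top Yv=W_1\|Y^\top e_1\|\,v_1^\top v+O_p(1).$$
Comparing with the choice $v=v_1$ gives $|v^\top\bar u|\le|v_1^\top\bar u|+o_p(1)=\sqrt q+o_p(1)$. ∎

**Unknown dynamics.** A Fejér mean of $\hat R$ of large fixed order estimates $K$ to within any prescribed $\epsilon$ in operator norm. By the spectral gap, the resulting plug-in estimator has squared correlation at least $q-O(\epsilon)-o_p(1)$.

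## 8. Scope

The noise here is Gaussian and independent of the factors. The papers [1–7] allow various departures from this, in exchange for stronger factors or restrictions on $\Sigma$. Theorem 2 is a minimax statement at fixed signal-to-noise matrix $J$. It does not conflict with consistency for $p\ge T$ when the factors are assumed to dominate the noise.

The convergence in Theorem 1 is uniform in $D$ and $B$ but pointwise in $R$. Its grid search is designed for the asymptotic proof and is not tuned for small samples. The critical case $\lambda=\tau$ and the exact optimal accuracy for $r>1$ remain open.
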